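# String Attractors Are Reachable

Claude

*Autonomous unpublished manuscript*

## Abstract

Let γ be the size of a smallest string attractor of a string of length n over an alphabet of polynomial size. It has been open whether every string can be stored in O(γ) words, that is, in O(γ log n) bits. We prove that it can. The encoder and decoder are deterministic and run in polynomial time, and neither needs an attractor. The bound holds even for a fractional relaxation of γ. As a consequence, we determine the logarithm of the number of strings with an attractor of a given size, up to a constant factor.

## 1. Introduction

A *string attractor* of T[1..n] is a set of positions such that every nonempty factor (substring) of T has an occurrence containing one of them. Let γ(T) be the minimum size of an attractor. Kempa and Prezza [8] introduced this measure and showed that it is NP-hard to compute. They also showed that, up to constants, it is a lower bound on the sizes of Lempel–Ziv parses, grammars, run-length Burrows–Wheeler transforms and bidirectional macro schemes.

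A measure is *reachable* if every string can be encoded in a number of Θ(log n)-bit words proportional to the measure. Whether γ is reachable is a long-standing question in the theory of repetitive strings [9, 11, 12, 14].

### Previous results

* Kempa and Prezza [8] gave an encoding in O(γ log(n/γ)) words.
* Kociumaka, Navarro and Prezza [9] improved this to O(δ log((n log σ)/(δ log n))) words. Here σ is the alphabet size, and δ ≤ γ is the maximum over ℓ of the number of distinct length-ℓ factors divided by ℓ. They proved this bound optimal in terms of δ, so δ is not reachable. They noted that it was unknown whether even o(γ log n) words always suffice.
* Bannai et al. [1] showed that Thue–Morse words, which have γ = O(1), need macro schemes of size b = Θ(log n). Thus macro schemes cannot reach γ. The measure has been believed to be unreachable [13].
* Navarro, Romana and Urbina [12] conjectured that the suffixient-set measure χ ≥ γ is unreachable, which would have implied the same for γ. In 2026, Shibata and Bannai [14] refuted this by proving b = O(χ). They list the reachability of γ as still open.

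For γ ≤ n^{1−ε}, the best known general guarantee was therefore O(γ log² n) bits.

### New results

A *fractional attractor* of T assigns a mass λ_p ≥ 0 to each position p so that every nonempty factor u satisfies

$$\sum_{I:\;T[I]=u}\lambda(I)\ \ge\ 1,\qquad\text{where }\lambda(I)=\sum_{p\in I}\lambda_p .$$

Here I ranges over intervals. Let γ\*(T) be the least total mass of a fractional attractor. Clearly 1 ≤ γ\* ≤ γ. Logarithms are binary.

**Theorem 1.** There is a lossless code, with deterministic polynomial-time encoding and decoding, that represents every T ∈ [1..σ]ⁿ, n ≥ 2, in

$$O\big(\gamma^*(T)\,(\log n+\log\sigma)\big)\ \text{bits}.$$

In particular, for σ = n^{O(1)}, every string is represented in O(γ) words.

**Theorem 2.** Let A(n,σ,k) be the number of strings T ∈ [1..σ]ⁿ with γ(T) ≤ k. Uniformly for 2 ≤ σ ≤ n and 2 ≤ k ≤ n,

$$\log A(n,\sigma,k)=\Theta\big(\min\{k\log n,\ n\log\sigma\}\big).$$

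Since γ = O(b), Theorem 1 also compresses to O(b) words in polynomial time, although no polynomial-time constant-factor approximation of b is known [15]. Our output is not a macro scheme.

### The idea and its sources

Our construction resembles the indexing principle of Mäkinen, Cazaux, Equi, Norri and Tomescu [10] for founder block graphs. A repeat-free segment identifies its node from its letters alone. All matches containing the segment therefore pass through one place, where they split into a search in a trie of left contexts and a search in a trie of right contexts.

Our code has a similar left–right split. At each length scale we choose *cores*, which are words recognized from their letters alone. Each core has a sorted list of left contexts (rows) and a sorted list of right contexts (columns), and the decoder knows these lists from the previous scale. The encoder says which pairs of contexts occur together, by sending a quadtree. All occurrences of a word containing a core fall in one rectangle of one grid, so that rectangle receives attractor mass at least 1.

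To bound the quadtrees, we put a weight on factors that can only decrease under extension. We show that an attractor position pays O(1) bits per scale, plus a term proportional to the logarithm of the factor by which the weights of its contexts drop at that scale. These drops telescope to O(log n).

Several ingredients are standard. Our nonperiodic cores are a variant of the synchronizing sets of Kempa and Kociumaka [7], sampled by min-wise hashing with limited independence as in Indyk [5]. Grids of left and right contexts go back to Kärkkäinen and Ukkonen [6], and the quadtree encoding is that of k²-trees [2]. Dubé and Beaudoin [3] also describe a string through its factors in order of length.

The proof is self-contained apart from elementary facts and the Fine–Wilf theorem [4]: a word of length at least q+q′ with periods q and q′ has period gcd(q,q′).

## 2. A weight on factors

Extend T to a bi-infinite word S by putting a new letter # at every position outside [1..n]. From now on, factors and occurrences refer to S. Write S(i..j] for S[i+1..j], and F_ℓ for the set of factors of length ℓ. Then |F_ℓ| ≤ n+ℓ, and F_ℓ determines F_j for all j ≤ ℓ. The string T is the only member of F_n that contains no #.

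The rest of this section, apart from the definition of scales, is used only in the analysis.

Fix an optimal fractional attractor of T. Set λ₀ = λ_{n+1} = 1, and give the other new positions mass 0. The total mass is Λ = γ\*+2 ≤ min{3γ\*, n+2}. Every nonempty factor u of S satisfies

$$\sum_{I:\;S[I]=u}\lambda(I)\ge1. \tag{1}$$

Indeed, a power of # has an occurrence ending at 0, and an occurrence of any other factor containing # contains 0 or n+1. Summing (1) over F_ℓ gives |F_ℓ| ≤ ℓΛ.

Let span(I,p) be the number of positions in the smallest interval containing I and p. For a nonempty finite interval I and a nonempty word u, define

$$\omega(I)=\sum_p\frac{\lambda_p}{\operatorname{span}(I,p)^2},\qquad W(u)=\sum_{I:\;S[I]=u}\omega(I).$$

If I ⊆ J, then ω(I) ≥ ω(J). A set of words is *prefix-free* (*suffix-free*) if no member is a proper prefix (suffix) of another.

**Lemma 1.**

(a) Every u ∈ F_ℓ has W(u) ≥ 1/ℓ², and Σ_{u∈F_ℓ} W(u) ≤ 3Λ/ℓ.

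(b) If 𝒱 is prefix-free, then Σ_{v∈𝒱} W(uv) ≤ W(u). If 𝒱 is suffix-free, then Σ_{v∈𝒱} W(vu) ≤ W(u).

(c) At most ℓ²W(u) members of F_ℓ have u as a prefix. The same holds for suffixes.

(d) Consider a set of intervals of length at least m whose left endpoints are pairwise at least m/2 apart. Its total ω-weight is O(Λ/m²). The same holds for right endpoints.

*Proof.* (a) If p ∈ I, then span(I,p) = |I|, so the lower bound follows from (1). For fixed p,

$$\sum_{|I|=\ell}\operatorname{span}(I,p)^{-2}=\frac{\ell}{\ell^2}+2\sum_{j>\ell}\frac1{j^2}\le\frac3\ell .$$

(b) An occurrence of u extends to an occurrence of at most one of the words in the sum, and extension does not increase ω.

(c) Combine (b) with the lower bound in (a).

(d) Fix p. For each j ≥ 0, O(1) of the endpoints have distance in [jm/2, (j+1)m/2) from p. Their intervals have span at least max{m, jm/2}. Sum over j and then over p. ∎

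The *scales* are the numbers m in the sequence 8, 12, 16, 24, 32, 48, … that satisfy 10m < n. The sequence consists of the numbers 8·2^i and 12·2^i. Each term is divisible by 4 and is at most 3/2 times the preceding one. There are O(log n) scales.

Define the *drop* of a position p at scale m by

$$\Delta_m(p)=\log\frac{W(S(p..p+m/4])}{W(S(p..p+32m])}+\log\frac{W(S[p-m/4..p-1])}{W(S[p-32m..p-1])}.$$

By Lemma 1(b), both terms are nonnegative, and

$$W(S(p..p+e])\le 2^{\Delta_m(p)}\,W(S(p..p+e'])\qquad(m/4\le e\le e'\le32m). \tag{2}$$

The mirror inequality holds to the left of p.

**Lemma 2.** For every p, Σ_m Δ_m(p) = O(log n).

*Proof.* The function φ(e) = −log W(S(p..p+e]) is nondecreasing. By Lemma 1(a), φ(1) ≥ −log(3Λ) and φ(4n) ≤ 2 log(4n). The first term of Δ_m(p) is φ(32m) − φ(m/4), and 32m < 4n. Each increment φ(e+1) − φ(e) is counted only at the O(1) scales with m/4 ≤ e < 32m. Hence the first terms sum to O(log n). The second terms are symmetric. ∎

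## 3. Cores and bridges

Let Q be the least prime above 2n, so Q ≤ 4n. A *seed* is a polynomial h of degree at most 4 over the field with Q elements. One seed serves all scales. Probabilities and expectations refer to a uniformly random seed.

Fix a scale m.

### Anchors

The *hash* of a word in F_m is the value of h at its lexicographic rank in F_m, read as an integer in [0..Q−1]. Since |F_m| < Q, the hashes of distinct words are uniform and 5-wise independent.

A word Z ∈ F_{2m} is an *anchor* if both of the following hold:

* Z has more than m/4 distinct factors of length m.
* The minimum hash among these factors is attained by the length-m prefix or the length-m suffix of Z. Ties are allowed.

A word of length m is *periodic* if its least period is at most m/4.

**Lemma 3.**

(a) For every seed, every factor of length 3m contains an anchor or a periodic word.

(b) Each Z ∈ F_{2m} is an anchor with probability at most 34/m.

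*Proof.* (a) Choose a length-m subword of minimum hash. It is the prefix or the suffix of some length-2m subword Z. If Z is not an anchor, it has at most m/4 distinct factors of length m. Two of those at offsets 0, …, m/4 are then equal, and the first of the two has a period at most m/4.

(b) We may assume that Z has d ≥ m/4+1 distinct factors of length m. Fix one of them and condition on its hash being v. Let B count the others with hash below v. Then B is a sum of 4-wise independent indicators with mean μ = (d−1)v/Q, so E(B−μ)⁴ ≤ μ+3μ². Hence Pr[B=0] ≤ min{1, 4/μ²}.

The fixed factor therefore attains the minimum with probability at most

$$\frac1Q\left(1+\int_0^\infty\min\Big\{1,\frac{4Q^2}{(d-1)^2v^2}\Big\}\,dv\right)=\frac1Q+\frac4{d-1}\le\frac{17}m .$$

Apply this to the prefix and to the suffix. ∎

### Runs

If P is periodic with least period q, then P[1..q] is primitive. Call its least rotation the *root* of P. An occurrence of P extends to a unique maximal interval with period q, called a *run*. A run may be infinite, but it has at least one finite end because S has no period.

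By Fine–Wilf and primitivity, all length-m factors of a run are periodic with the same root.

Two distinct runs overlap in fewer than m/2 positions. Otherwise Fine–Wilf and primitivity would make their periods equal, and maximality would make the runs equal. Since runs have length at least m, we obtain:

> **(∗)** The finite left ends of distinct runs are more than m/2 apart. So are their finite right ends.

A *run core* is a factor aRb, where a and b are letters and:

* m ≤ |R| < 16m;
* R[1..m] is periodic, with least period q;
* R has period q, but neither aR nor Rb does.

In every occurrence of a run core, R occupies exactly a run.

### Families and grids

A *core* is an anchor or a run core. A word that is both is treated as two different cores. For an anchor Z, put head(Z) = tail(Z) = Z. For a run core, head(Z) and tail(Z) are its first and last m+1 letters.

A *bridge* is a triple (X,Z,Y), written XZY, such that Z is a core, |X| = |Y| = 8m, and XZY is a factor. Its length is at most 32m+1. Its *row* is X·head(Z), and its *column* is tail(Z)·Y. Every occurrence of a core extends to exactly one occurrence of a bridge with that core.

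We group bridges into *families*, each with a list of rows and a list of columns.

* **Each anchor Z is a family.** It contains the bridges with core Z. Its rows are all factors XZ with |X| = 8m. Its columns are all factors ZY with |Y| = 8m. Its bridges have *label* 0.
* **Each root f of a periodic factor is a family.** Put q = |f|. The family contains the bridges whose run core aRb has root f, and such a bridge has *label* ⌊|R|/q⌋. Its rows are all factors XaP where |X| = 8m, P is periodic with root f, and aP does not have period q. Its columns PbY are defined symmetrically.

Sort the rows of each family by their reversals, and sort the columns lexicographically. Number both lists from 0. Rows with a common suffix are consecutive, and so are columns with a common prefix. Let n_f ≥ 1 be the total number of rows and columns of family f.

All rows and columns have length at most 10m. Therefore **the families and their lists can be computed from F_{10m} and the seed.**

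A bridge is determined by its family, label, row and column. This is clear for anchors. For a run core, the row and column give X, a, b, Y and the first and last m letters of R. The q rotations of the root are distinct, so these data determine |R| mod q. The label then determines |R|, and hence R.

**Lemma 4.**

(a) E Σ_{cores Z} W(Z) = O(Λ/m²).

(b) E Σ_f n_f = O(Λ).

(c) For each p, the expected number of bridge occurrences containing p is O(1). For bridges with run cores, this number is O(1) for every seed.

*Proof.* Consider anchors first. Lemmas 1(a) and 3(b) give (a). By Lemma 1(c), an anchor Z has

$$n_Z\le2(10m)^2\,W(Z), \tag{3}$$

which gives (b). There are 18m intervals of length 18m containing p, and each has an anchor at its centre with probability at most 34/m. This gives (c).

Now consider runs. By (∗) and Lemma 1(d), all occurrences of run cores have total weight O(Λ/m²), which gives (a). The same bound holds for all occurrences of rows of root families, and for all occurrences of their columns. Each row or column has weight at least (10m)^{−2}, which gives (b). Part (c) follows from (∗) and the bound on bridge length. ∎

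## 4. The code

The codeword begins with n, σ, the seed and an explicit list of F₈₀, all in self-delimiting form. Since |F₈₀| ≤ 80Λ, this header takes O(log n + Λ log(σ+1)) bits.

One message per scale follows, in increasing order of scale. The message at scale m lets a decoder that knows F_{10m} compute F_{15m}.

A bridge with family f, label z, row number i and column number j *occupies* the *level-t cell*

$$\big(f,\ z,\ \lfloor i/2^t\rfloor,\ \lfloor j/2^t\rfloor\big).$$

The message treats the families in a fixed order, say anchors and then roots, each lexicographically. For each family f it has the following parts.

1. **Labels.** For a root of length q, list the labels used by its bridges. Each takes ⌈log(16m/q)⌉ bits and one continuation bit, and one further bit ends the list. For an anchor nothing is sent, since label 0 is always used.
2. **Quadtrees.** For each used label, start with the single occupied cell at level ⌈log n_f⌉. For each occupied cell at a positive level, send four bits saying which of its four subcells are occupied, and recurse into those.
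3. **Long-run flags.** For each row XaP of a root family, extend P periodically to the right to a word P⁺ of length 16m. Send one bit saying whether XaP⁺ is a factor. Do the symmetric thing for each column. Call the extended words that are factors *flagged words*.

Parts 1 and 2 determine all bridges. Part 3 determines all flagged words.

**Lemma 5.** For every seed, F_{15m} is the set of length-15m factors of the bridges and flagged words.

*Proof.* Bridges and flagged words are factors of S, which gives one inclusion. For the other, let J be an interval of length 15m. Apply Lemma 3(a) to its middle 3m positions.

If they contain an anchor, J extends at most 7m positions beyond it on each side. So J lies in a bridge occurrence.

Otherwise they contain a periodic word, lying in a run R. Then J extends at most 8m positions beyond R on each side. If |R| < 16m, then J again lies in a bridge occurrence. Suppose |R| ≥ 16m.

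* If J starts before R, it ends within the first 15m positions of R. It thus lies in the flagged word at the left end of R. The case where J ends after R is symmetric.
* If J ⊆ R, take a finite end of R. By periodicity, S[J] occurs within the 16m positions of R nearest that end. It is thus a factor of a flagged word. ∎

The next term m′ of the scale sequence satisfies 10m′ ≤ 15m, so decoding can continue. At the end the decoder knows F_ℓ for some ℓ ≥ n, and recovers T. If n ≤ 80, the header already suffices.

## 5. The length of the code

Fix a scale m and write Δ = Δ_m. We prove the following bound.

**Proposition 6.** The expected length of the message at scale m is

$$O\Big(\sum_p\lambda_p\,(1+\Delta(p))\Big).$$

### 5.1 Positions inside run cores

Every position of a run core aRb has at least m/2 letters of R strictly after it, or at least m/2 strictly before it. We state the next lemma for the first case. Its mirror image, with rows in place of columns, covers the second.

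For a column V of a root family f, let V⁻ be V without its first m/2 letters. By periodicity, V⁻ determines V within the family. Put H_f = Σ_V W(V⁻), summed over the columns of f.

**Lemma 7.** Consider an occurrence of a bridge with run core aRb, root f of length q, and column V. Let p be a position in its core that is followed by at least m/2 letters of R. Then

(a) m/q ≤ 4·2^{Δ(p)};

(b) W(V⁻) ≥ 2^{−Δ(p)} H_f.

*Proof.* Let G be the part of the bridge after p. Thus G = R′bY, where R′ is a suffix of R with |R′| ≥ m/2. Let c be the first m/4 letters of G. By (2),

$$W(c)\le2^{\Delta(p)}\,W(G). \tag{4}$$

For an occurrence of c, define its *break* to be the first position β after it with S[β] ≠ S[β−q], if there is one. Note that |c| ≥ q.

(a) Every occurrence of G contains copies of c at offsets 0, q, …, ⌊m/(4q)⌋q. These copies lie within R′, and their break is the position of b. Different occurrences of G therefore give different copies of c. Each copy has at least the ω-weight of the occurrence containing it, so W(c) ≥ (m/(4q))·W(G). Now apply (4).

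(b) Let U be any column of f. The first m/2 letters of U⁻ form a factor of a power of f, and so does c. Since m/2 ≥ |c|+q, those letters contain c. Fix one such copy for each U.

In any occurrence of U⁻, the break of that copy is at letter m/2+1 of the occurrence. All the words U⁻ have the same length, so the copy of c determines the occurrence, and hence U. It follows that H_f ≤ W(c).

Finally, V⁻ is a suffix of G, so W(G) ≤ W(V⁻). Now apply (4). ∎

### 5.2 Counting occupied cells

Fix a level t ≥ 0, and put

$$\tau=2^t,\qquad r=2^{t/3}.$$

In this subsection we consider only families with n_f > τ. Let C_t be the number of occupied level-t cells in these families. For a fixed label, one row or one column of such a family meets at most

$$\lceil n_f/\tau\rceil\le2n_f/\tau \tag{5}$$

cells.

Call a position p *calm* if 2^{Δ(p)} ≤ r, and *wild* otherwise. This does not depend on the seed.

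Call a bridge XZY *tame* if some occurrence of it contains a calm position p satisfying one of the following conditions.

* **(L)** p lies in X, and x·head(Z) is a suffix of more than τ rows of the family, where x is the part of X after p.
* **(R)** p lies in Y, and tail(Z)·y is a prefix of more than τ columns of the family, where y is the part of Y before p.
* **(C)** p lies in Z.

**Lemma 8.** The expected number of level-t cells occupied by tame bridges is O(Λr²/τ).

*Proof.* We count separately for each condition.

*Conditions (L) and (R).* By symmetry it suffices to treat (L). Fix a core Z and a word Y of length 8m. For bridges with this Z and Y, the family, label and column are fixed.

Consider the words x, possibly empty, such that x·head(Z) is a suffix of more than τ rows and

$$W(x\cdot\operatorname{head}(Z))\le r\,W(xZY).$$

Let 𝒳 consist of those words that have no proper suffix with the same two properties. The set 𝒳 is suffix-free. By (2), if XZY satisfies (L), then X has a suffix in 𝒳.

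For x ∈ 𝒳, the rows ending in x·head(Z) form an interval of some size N > τ. Within the fixed column and label, they meet at most N/τ+2 ≤ 3N/τ cells. By Lemma 1(c),

$$N\le(10m)^2\,W(x\cdot\operatorname{head}(Z))\le100m^2r\,W(xZY).$$

Sum over x ∈ 𝒳 and then over Y, using Lemma 1(b) each time, and finally sum over Z. The number of cells is at most

$$\frac{300m^2r}{\tau}\sum_{\text{cores }Z}W(Z).$$

By Lemma 4(a), its expectation is O(Λr/τ).

*Condition (C) for anchors.* At least m letters of Z lie on one side of p. By symmetry, suppose they follow p.

For every Z ∈ F_{2m}, whether or not it is an anchor, define

$$\mathcal Y(Z)=\{Y\in F_{8m}:\ W(c)\le r\,W(cY)\text{ for some nonempty suffix }c\text{ of }Z\}.$$

This set does not depend on the seed. By (2), the bridges now being counted have Y ∈ 𝒴(Z).

Fix Y. Among the nonempty factors c with |c| ≤ 2m and W(c) ≤ rW(cY), keep those having no proper suffix of the same kind. Call this suffix-free set 𝒞_Y. Two applications of Lemma 1(b) give

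$$\sum_{Z:\;Y\in\mathcal Y(Z)}W(Z)\ \le\sum_{c\in\mathcal C_Y}W(c)\ \le\ r\sum_{c\in\mathcal C_Y}W(cY)\ \le\ r\,W(Y).$$

Summing over Y and using Lemma 1(a), we get

$$\sum_{Z\in F_{2m}}W(Z)\,|\mathcal Y(Z)|\le\frac{3r\Lambda}{8m}.$$

By (3) and (5), an anchor Z contributes at most 400m²W(Z)|𝒴(Z)|/τ cells. Each Z is an anchor with probability at most 34/m. The expected total is therefore O(Λr/τ).

*Condition (C) for run cores.* By symmetry, suppose that at least m/2 letters of R follow p. Lemma 7(a) gives m/q ≤ 4r. Labels are positive integers below 16m/q, so the family has at most 64r labels.

By Lemma 7(b), the column V of the bridge satisfies W(V⁻) ≥ H_f/r. At most r columns of f can satisfy this. By (5), the family contributes at most 64r·r·2n_f/τ cells. By Lemma 4(b), the expected total is O(Λr²/τ). ∎

The next lemma uses the attractor condition to account for all other cells.

**Lemma 9.**

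$$\mathbb E\,C_t=O\Big(\Lambda\,2^{-t/3}+\sum_{p:\;\Delta(p)>t/3}\lambda_p\Big).$$

*Proof.* Call two cells *neighbours* if they have the same family and label and each of their other two coordinates differs by at most 1. A cell has at most nine neighbours, including itself.

For every bridge occurrence and every wild position p in it, put a charge λ_p on the cell of that bridge. By Lemma 4(c), the expected total charge is O(Σ_{p wild} λ_p).

We claim that every occupied cell has at least one of these properties:

1. One of its neighbours is occupied by a tame bridge.
2. Its neighbours carry total charge at least 1.

Take a bridge XZY in the cell. Let x be the shortest suffix of X, possibly empty, such that x·head(Z) is a suffix of at most τ rows. It exists because X·head(Z) is a suffix of exactly one row. Similarly, let y be the shortest prefix of Y such that tail(Z)·y is a prefix of at most τ columns. Put w = xZy.

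Every occurrence of w extends, around the displayed Z, to an occurrence of a bridge X′ZY′. Different occurrences of w give different bridge occurrences. This bridge has the same core as XZY, and hence the same family and label. Its row ends in x·head(Z), so its row number differs from that of XZY by less than τ. The same holds for its column number. It therefore occupies a neighbouring cell.

Suppose that some occurrence of w contains a calm position p. If p lies in Z, the corresponding bridge satisfies (C). If p lies in x, the part of x after p is a proper suffix of x, so the minimality of x gives (L). If p lies in y, we get (R) in the same way. Property 1 follows.

Otherwise all positions of all occurrences of w are wild. Applying (1) to w gives property 2. This proves the claim.

Consequently, C_t is at most nine times the number of cells occupied by tame bridges, plus nine times the total charge. Apply Lemma 8, noting that r²/τ = 2^{−t/3}. ∎

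### 5.3 Proof of Proposition 6

**Flags and list terminators.** These take O(Σ_f n_f) bits, which has expectation O(Λ) by Lemma 4(b).

**Labels.** Assign each listed label to a run core Z having that family and label. The label costs at most log(m/q)+6 bits. By Lemma 7(a) and its mirror image, this is at most Δ(p)+8 for every position p in every occurrence of Z. By (1), the cost is therefore at most

$$\sum_{I:\;S[I]=Z}\ \sum_{p\in I}\lambda_p\,(\Delta(p)+8).$$

Different listed labels are assigned to different cores. By Lemma 4(c), each p lies in O(1) occurrences of run cores. The total cost is O(Σ_p λ_p(1+Δ(p))).

**Quadtrees.** A family f uses four bits for each occupied cell at level t+1, for 0 ≤ t < ⌈log n_f⌉. These are exactly the values of t with 2^t < n_f. A family has no more occupied cells at level t+1 than at level t. The quadtrees thus take at most 4Σ_{t≥0} C_t bits. By Lemma 9, the expectation is

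$$O\Big(\Lambda\sum_{t\ge0}2^{-t/3}+\sum_p\lambda_p\,\big|\{t\ge0:\ t<3\Delta(p)\}\big|\Big)=O\Big(\sum_p\lambda_p\,(1+\Delta(p))\Big).\qquad∎$$

### 5.4 Proof of Theorem 1

Sum Proposition 6 over the O(log n) scales. Linearity of expectation applies even though the scales share a seed. By Lemma 2, the expected total length of the messages is

$$O\Big(\sum_p\lambda_p\sum_m\big(1+\Delta_m(p)\big)\Big)=O(\Lambda\log n).$$

Adding the header and using Λ ≤ 3γ\*, the expected codeword length is O(γ\*(log n + log σ)).

Every seed gives a correctly decodable codeword. The encoder tries all Q⁵ = O(n⁵) seeds and outputs a shortest codeword, whose length is at most the expectation.

For a fixed seed, both algorithms handle only factors of length O(n), of which there are O(n²). They list, sort and hash these factors, test their periods, and traverse quadtrees of depth O(log n). All of this takes time polynomial in n and log σ. Neither algorithm uses λ, W or Δ. ∎

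## 6. Proof of Theorem 2

The upper bound follows from Theorem 1 and from A(n,σ,k) ≤ σⁿ.

For the lower bound, the constant strings give A(n,σ,k) ≥ 2, so we may assume that n is large. There are three cases.

**Case k ≤ √n.** Consider the binary strings consisting of exactly k maximal blocks of equal letters. The first positions of the blocks form an attractor. The number of these strings is at least

$$\binom{n-1}{k-1}\ge(n/k)^{k-1}\ge n^{(k-1)/2}.$$

**Case k > √n and σ > √k.** Choose the first k−1 letters freely and set the remaining letters to 1. The first k positions form an attractor. This gives σ^{k−1} ≥ n^{(k−1)/4} strings.

**Case k > √n and σ ≤ √k.** Put ℓ = ⌊(log_σ k)/2⌋ ≥ 1 and s = min{⌊k/2⌋, ⌊n/ℓ⌋}. Concatenate s arbitrary blocks of length ℓ, and pad with 1s to length n. Mark the first position of each block, the first position of the padding if there is one, and all positions in one copy of each distinct block.

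An occurrence containing no mark lies inside one block or inside the padding. In either case the same factor has another occurrence containing a mark. So the marks form an attractor, of size at most

$$k/2+1+\ell\sigma^{\ell}\le k/2+1+\sqrt k\,\log k\le k.$$

The logarithm of the number of these strings is sℓ log σ = Ω(min{k log k, n log σ}), and log k > (log n)/2. ∎

## 7. Scope

Theorem 1 settles the reachability of γ. Theorem 2 shows that, for σ ≤ n, the better of this code and the plain encoding is worst-case optimal up to a constant factor for every attractor bound k ≥ 2.

The code is decoded as a whole, and we have not optimized its polynomial running time. We make no claim about fast random access or pattern matching in O(γ) words.
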